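\documentclass[a4paper]{article}
\usepackage[left=25truemm,right=25truemm,top=30truemm,bottom=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\NS}{\operatorname{NS}}

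\title{Automorphisms of K\"ahler Manifolds and Lehmer's Problem:\\
An Entropy Bound in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the topological entropy of an automorphism of a compact K\"ahler manifold $X$ is either zero or at least $c(\eps)\,b_2(X)^{-\eps}$, for every $\eps>0$. The constant does not depend on $X$ or on its dimension. This carries the $\eps$-form of Dobrowolski's theorem from Salem numbers and Mahler measures over to all holomorphic automorphisms. The same bound with $\eps=0$ would imply Lehmer's conjecture.
\end{abstract}

\section{Introduction}
Let $f$ be an automorphism of a compact connected K\"ahler manifold $X$ of dimension $n$. How small can its topological entropy $\htop(f)$ be, if it is not zero? By the theorems of Gromov \cite{Gr03} and Yomdin \cite{Yo87}, we have $\htop(f)=\max_p\log\lambda_p$, where the \textit{dynamical degree} $\lambda_p=\lambda_p(f)$ is the spectral radius of $f^*$ on $H^{p,p}(X,\bR)$. So the question is one about algebraic integers.

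For a surface, $f^*$ is a lattice isometry, and $\lambda_1$ is $1$ or a Salem number (quadratic units included), see \cite{Mc02}. McMullen showed that the least value above $1$ is Lehmer's number \cite{Mc07}, and that it occurs on a projective K3 surface \cite{Mc16}. The Salem numbers which occur on K3 surfaces have been studied by Bayer-Fluckiger and Taelman \cite{BT20}, Bayer-Fluckiger \cite{Ba22} and Takada \cite{Ta22,Ta24}. Hyperk\"ahler manifolds also carry an invariant quadratic form. For the known deformation types, Martin and Mezzedimi \cite{MM26} found the least first dynamical degrees in the projective case, and Bayer-Fluckiger, Muller and Sch\"utt \cite{BMS26} studied the nonprojective case.

If the dimension is arbitrary, the question contains Lehmer's problem. Let $P\in\bZ[x]$ be monic of degree $n$ with $P(0)=\pm1$, and let $E$ be an elliptic curve. The companion matrix of $P$ defines an automorphism of $E^n$ with
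\begin{equation}\label{eq:torus}
\htop=2\log M(P),\qquad b_2(E^n)=n(2n-1),
\end{equation}
where $M(P)$ is the Mahler measure. Lehmer's conjecture says that $\log M(P)$ is zero or larger than an absolute positive constant. Dobrowolski \cite{Do79} proved this up to a logarithmic factor. In particular, a nonzero $\log M(P)$ is at least $c(\eps)n^{-\eps}$ for every $\eps>0$.

Dobrowolski's theorem applies to surfaces, hyperk\"ahler manifolds and tori because their entropies are logarithms of Mahler measures. For a general $X$ no such description is known. The number $\lambda_1$ is an algebraic integer of degree at most $b_2(X)$, and none of its conjugates has larger absolute value. Hence Dimitrov's solution of the Schinzel--Zassenhaus conjecture \cite{Di19} gives
\[
\htop(f)\geq\log\lambda_1\geq\frac{\log 2}{4\,b_2(X)}\qquad\text{if }\htop(f)>0.
\]
This is the best earlier bound known to us that is uniform in the dimension; see \cite{Ca18} for related questions. We replace the exponent $1$ of $b_2(X)$ by an arbitrary $\eps>0$.

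\begin{theorem}\label{th:main}
For every $\eps>0$ there is a constant $c(\eps)>0$ with the following property. If $f$ is an automorphism of positive entropy of a compact connected K\"ahler manifold $X$, of any dimension, then
\[
\htop(f)\geq c(\eps)\,b_2(X)^{-\eps}.
\]
If $X$ is projective, then $b_2(X)$ may be replaced by the Picard number $\rho(X)$.
\end{theorem}

As a consequence, we obtain a bound of Schinzel--Zassenhaus type in which the dimension takes the place of the degree.

\begin{corollary}\label{cor:first}
Under the same assumptions, $\lambda_1(f)\geq 1+c(\eps)\,(\dim X)^{-1}\,b_2(X)^{-\eps}$.
\end{corollary}

We do not reach $\eps=0$ in Theorem \ref{th:main}; by \eqref{eq:torus}, that would prove Lehmer's conjecture. The exponent of $\dim X$ in Corollary \ref{cor:first} is optimal, since $P=x^n-x-1$ gives $\lambda_1=1+O(1/n)$ on $E^n$.

The proof does not compare the entropy with a Mahler measure. It uses instead the following two conditions on a tuple $\nu_1,\dots,\nu_r$ of positive real algebraic units. Here $\sigma$ ranges over $\Gal(\overline\bQ/\bQ)$, with $\overline\bQ\subset\bC$.
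\begin{gather}
\log|\sigma\nu_i|\in\bQ\log\nu_1+\dots+\bQ\log\nu_r\quad\text{for all $\sigma$ and $i$.}\tag{Abs}\label{eq:Abs}\\
\text{If $\sigma\nu_i/\nu_i$ is a root of unity for every $i$, then $\sigma\nu_i=\nu_i$ for every $i$.}\tag{Tor}\label{eq:Tor}
\end{gather}
A single Salem number satisfies both, so such tuples are a higher rank analog of Salem numbers. We will show that every automorphism gives rise to one, made of ratios of its dynamical degrees. Theorem \ref{th:main} then follows from an arithmetic statement.

\begin{theorem}\label{th:arith}
For every $\eps>0$ there is a constant $c'(\eps)>0$ with the following property. Let $r\leq d$, and let $\nu_1,\dots,\nu_r$ be positive real algebraic units of degree at most $d$, not all equal to $1$, which satisfy \eqref{eq:Abs} and \eqref{eq:Tor}. Then
\[
\Lambda:=\max_\sigma\sum_{i=1}^r\bigl|\log|\sigma\nu_i|\bigr|\ \geq\ c'(\eps)\,d^{-\eps}.
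\]
\end{theorem}

Neither condition can be dropped, even for $r=1$. The $k$-th root of a fixed Salem number satisfies \eqref{eq:Abs} and has $\Lambda=O(1/k)$. The positive root of $x^d-x-1$ satisfies \eqref{eq:Tor} and has $\Lambda=O((\log d)/d)$.

Our proof of Theorem \ref{th:arith} rests on the height bound of Amoroso and David \cite{AD99} and on the classification of finite simple groups. The idea of applying that bound to independent conjugates, found by means of Minkowski's theorem on finite matrix groups, comes from \cite{AD99} and from the work of Amoroso and Masser on Galois extensions \cite{AM16}. We use it to show that the Galois group of a counterexample has a large alternating composition factor $A_K$. In that case heights can really be as small as $1/K$, and the missing factor $K$ is recovered from \eqref{eq:Abs} by choosing $\sigma$ with a biased distribution.
\smallskip

In \S\ref{sec:prelim} we state the known results that are needed. In \S\ref{sec:mult} we prove the properties of dynamical degrees which lead to \eqref{eq:Abs} and \eqref{eq:Tor}. The proof of Theorem \ref{th:arith} occupies \S\ref{sec:galois} and \S\ref{sec:alt}. Theorem \ref{th:main} and its corollary are deduced in \S\ref{sec:entropy}.

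\section{K\"ahler classes, heights and finite groups}\label{sec:prelim}

\subsection{Dynamical degrees}
Let $X$, $f$ and $n$ be as above, with $n\geq2$. We write $F$ for $f^*$ acting on cohomology, and identify $H^{2n}(X,\bC)$ with $\bC$. For any K\"ahler class $\omega$ we have
\[
\lambda_p=\lim_{N\to\infty}\bigl((F^N\omega)^p\,\omega^{n-p}\bigr)^{1/N}.
\]
The sequence $\lambda_0=1,\lambda_1,\dots,\lambda_n=1$ is log-concave. Thus the ratios $\mu_p:=\lambda_p/\lambda_{p-1}$ satisfy $\mu_1\geq\dots\geq\mu_n$. These are the cohomological Lyapunov multipliers studied by Xie \cite{Xi25}; we call them the \textit{multipliers} of $f$. By Yomdin's theorem for $f$ and $f^{-1}$,
\begin{equation}\label{eq:yomdin}
\bigl|\log|\chi|\bigr|\leq\htop(f)\quad\text{for every eigenvalue $\chi$ of $F$ on $H^*(X,\bC)$.}
\end{equation}
Since $F$ is a ring automorphism, a product of generalized eigenvectors lies in the generalized eigenspace of the product of their eigenvalues.

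\subsection{Hodge index inequalities}
For the first proposition see \cite{Gr90,DN06}, and for the second see \cite{Po16} and \cite[\S5]{LX17}.

\begin{proposition}\label{prop:hodge}
Let $\gamma$ be a K\"ahler form and $\Omega$ a product of $n-2$ K\"ahler forms. The quadratic form $y\mapsto y^2\,\Omega$ is negative definite on the hyperplane $y\,\gamma\,\Omega=0$. This holds both for real $(1,1)$-forms at a point and for $H^{1,1}(X,\bR)$. In particular, in both settings, multiplication by $\Omega$ is an isomorphism from bidegree $(1,1)$ to bidegree $(n-1,n-1)$, and
\[
(y^2\,\Omega)(\gamma^2\,\Omega)\leq(y\,\gamma\,\Omega)^2.
\]
\end{proposition}

\begin{proposition}\label{prop:rKT}
There is a constant $C_n$, depending only on $n$, such that all K\"ahler classes $a,b,c$ satisfy $(b^n)(a^pc^{n-p})\leq C_n\,(a^pb^{n-p})(b^pc^{n-p})$.
\end{proposition}

\subsection{Heights}
Let $\hgt$ denote the absolute logarithmic Weil height. If $z$ is a unit of a Galois number field with group $G$, then
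\begin{equation}\label{eq:height}
2\hgt(z)=\bE_{g\in G}\bigl|\log|gz|\bigr|,
\end{equation}
where $\bE$ denotes the average.

\begin{theorem}[{\cite[Th\'eor\`eme 1.6]{AD99}}]\label{th:AD}
For every $s\geq1$ there are $c_s,\kappa_s>0$ such that any multiplicatively independent algebraic numbers $z_1,\dots,z_s$ in a number field of degree at most $D$ satisfy
\[
\hgt(z_1)\cdots\hgt(z_s)\geq c_s\,D^{-1}(\log3D)^{-\kappa_s}.
\]
\end{theorem}

\subsection{Finite groups}
By Minkowski's theorem (see \cite{Se07}), the order of a finite subgroup of $\mathrm{GL}_\rho(\bQ)$ divides $(2\rho)!$. For a nonabelian finite simple group $T$, let $m(T)$ be the least index of a proper subgroup.

\begin{proposition}\label{prop:CFSG}
\leavevmode
\begin{enumerate}
\item[\textup{(i)}] Along a sequence of such groups with $\log|T|/\log m(T)\to\infty$, almost all terms are alternating or classical, and the degree, or the dimension of the natural module, tends to infinity.
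\item[\textup{(ii)}] There is an absolute constant $C$ with the following property. For each $j\geq3$, every simple classical group $T$ of sufficiently large dimension has a subgroup $U$ which is a nontrivial quotient of some $\mathrm{SL}_j(q)$, and whose centralizer in $\Aut(T)$ has index at most $m(T)^{Cj}$.
\end{enumerate}
\end{proposition}
\begin{proof}
A simple group of Lie type of rank $l$ over $\bF_q$ satisfies $|T|\leq q^{O(l^2)}$, $|\mathrm{Out}(T)|\leq q^{O(l)}$ and $m(T)\geq q^{cl}$ with an absolute $c>0$, see \cite[\S\S5.1--5.3]{KL90}. So (i) follows from the classification.

For (ii), let $\mathrm{SL}_j$ act on a totally singular $j$-space, dually on an opposite one, and trivially on the orthogonal complement of their sum. In the linear case, let it act on a direct summand of dimension $j$. Its image is centralized by the classical group of the complement, which has index $q^{O(jl)}$ in $T$ by the order formulas.
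\end{proof}

\begin{proposition}[{\cite[Theorem 5.2A]{DM96}}]\label{prop:DM}
Fix $u\geq1$, and let $K$ be sufficiently large. If $H\subset A_K$ is a subgroup of index less than $\binom Ku$, then there is a set $J\subset\{1,\dots,K\}$ with $|J|<u$ such that $H$ preserves $J$ and contains the pointwise stabilizer of $J$.
\end{proposition}

The set $J$ is unique, because its complement is the longest orbit of $H$.

\section{Multipliers and their conjugates}\label{sec:mult}

\subsection{Products of eigenclasses}
Let $V$ be $H^{1,1}(X,\bR)$, or $\NS(X)\otimes\bR$ if $X$ is projective. In the projective case, Xie \cite{Xi25} proved that the multipliers are eigenvalues of $F$ on $V$, and described when sums of generalized eigenspaces meet the ample cone. We need the following more precise statement.

\begin{proposition}\label{prop:frame}
\leavevmode
\begin{enumerate}
\item[\textup{(i)}] There are generalized eigenvectors $y_1,\dots,y_n\in V$ of $F$, with eigenvalues $\mu_1,\dots,\mu_n$, such that $y_1\cdots y_n\neq0$.
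\item[\textup{(ii)}] Every eigenvalue $\chi$ of $F$ on $H^2(X,\bC)$ satisfies $\log|\chi|\in\bQ\log\mu_1+\dots+\bQ\log\mu_n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Sigma$ be the set of positive real eigenvalues of $F$ on $V$. Let $V_\alpha$ be the generalized eigenspace of $\alpha\in\Sigma$, and put $V_+=\bigoplus_{\alpha\in\Sigma}V_\alpha$. A complex number outside $\bR_{\geq0}$ is a root of a nonzero polynomial with nonnegative coefficients, since $0$ is a convex combination of its powers. A suitable product $P_0$ of such polynomials satisfies $P_0(F)V\subset V_+$. Hence the K\"ahler classes in $V_+$ form a nonempty open subset of $V_+$.

Let $\cB$ be the set of $k=(k_\alpha)\in\bZ_{\geq0}^\Sigma$ with $\sum k_\alpha=n$ for which the polynomial function $\sum y_\alpha\mapsto\prod y_\alpha^{k_\alpha}$ on $V_+$ is nonzero. For $k\notin\cB$ the corresponding multilinear products vanish as well, by polarization. For $k\in\cB$ we have
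\begin{equation}\label{eq:prod}
\prod_\alpha\alpha^{k_\alpha}=1.
\end{equation}
Choose a K\"ahler class $\omega=\sum\omega_\alpha\in V_+$ such that $\omega_\alpha\neq0$ for all $\alpha\in\Sigma$, and $\prod\omega_\alpha^{k_\alpha}\neq0$ for all $k\in\cB$. Choose also a polynomial $P$ with positive coefficients such that the numbers $P(k):=\sum k_\alpha P(\alpha)$, for $k\in\cB$, are distinct. A generic $P$ of large degree will do.

For $\tau\geq0$ the class $\omega(\tau):=e^{\tau P(F)}\omega$ is K\"ahler. Its component $\omega_\alpha(\tau)$ is $e^{\tau P(\alpha)}$ times a polynomial in $\tau$. Thus, for real variables $s_\alpha$,
\begin{equation}\label{eq:expand}
\Bigl(\sum_\alpha s_\alpha\omega_\alpha(\tau)\Bigr)^n=\sum_{k\in\cB}Q_k(\tau)\prod_\alpha s_\alpha^{k_\alpha},
\end{equation}
where $Q_k(\tau)$ is $e^{\tau P(k)}$ times a nonzero polynomial. Let $k^0\in\cB$ maximize $P(k)$. List each $\alpha$ with multiplicity $k^0_\alpha$, as $\alpha_1\geq\dots\geq\alpha_n$.

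(i). It is enough to show that $\alpha_1\cdots\alpha_p=\lambda_p$ for all $p$. The left-hand side is an eigenvalue on $H^{p,p}(X,\bR)$, so it is at most $\lambda_p$. On the other hand, by Proposition \ref{prop:rKT}, the sequence
\[
u_N(\tau)=C_n\,\frac{(F^N\omega(\tau))^p\,\omega(\tau)^{n-p}}{\omega(\tau)^n}
\]
is submultiplicative in $N$. Hence $\lambda_p^N\leq u_N(\tau)$ for all $N$ and $\tau$. Take $\tau=N^2$ and expand the numerator. The terms of type $k^0$ contribute at most $N^{O(1)}(\alpha_1\cdots\alpha_p)^N$ to $u_N(N^2)$. The others contribute $O(e^{-cN^2})$ for some $c>0$. Therefore $\lambda_p\leq\alpha_1\cdots\alpha_p$.

(ii). Let $a:\bR_{>0}\to\bR$ be a group homomorphism with $a(\mu_i)=0$ for all $i$. We have to prove that $a(|\chi|)=0$.

We first show that $a$ vanishes on $\Sigma$. Suppose not, and let $\cB'$ be the set of $k\in\cB$ such that $k_\alpha>0$ and $a(\alpha)\neq0$ for some $\alpha$. For each $\alpha\in\Sigma$, one of $\omega_\alpha\omega^{n-1}$ and $\omega_\alpha^2\omega^{n-2}$ is nonzero by Proposition \ref{prop:hodge}. So $\cB'$ is not empty. Let $k$ maximize $P$ on $\cB'$. By (i) we have $k\neq k^0$. By \eqref{eq:prod} there are distinct $\alpha,\beta\in\Sigma$ with $k_\alpha,k_\beta>0$ and $a(\alpha),a(\beta)\neq0$. For real $u,v$ put
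\[
\varphi(t)=\bigl(\omega(\tau)+t\,u\,\omega_\alpha(\tau)+t\,v\,\omega_\beta(\tau)\bigr)^n.
\]
In the expansion \eqref{eq:expand} of $\varphi(t)$, only terms indexed by $\cB'$ depend on $t$. So, as $\tau\to\infty$,
\[
\varphi(0)\sim Q_{k^0},\qquad\varphi'(0)=O(|Q_k|),\qquad\varphi''(0)=\bigl(q(u,v)+o(1)\bigr)Q_k,
\]
where $q(u,v)=(k_\alpha u+k_\beta v)^2-k_\alpha u^2-k_\beta v^2$. The form $q$ is positive at $(1,1)$ and negative at $(k_\beta,-k_\alpha)$. Choose $(u,v)$ so that $q(u,v)Q_k>0$ for large $\tau$. Proposition \ref{prop:hodge} gives $\varphi(0)\varphi''(0)\leq\varphi'(0)^2$, and hence $Q_{k^0}=O(|Q_k|)$. This contradicts $P(k)<P(k^0)$.

Now let $v\neq0$ be an eigenvector for $\chi$ of pure Hodge type, and suppose that $a(|\chi|)\neq0$. Since $a$ vanishes on $\Sigma$ and $F$ is trivial on $H^{2n}(X,\bC)$, we get $v\,\omega^{n-1}=0$ and $v\,\bar v\,\omega^{n-2}=0$. This contradicts the Hodge--Riemann relations.
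\end{proof}

\begin{corollary}\label{cor:sum}
For every $\sigma\in\Gal(\overline\bQ/\bQ)$ we have $\sum_{i=1}^n\bigl|\log|\sigma\mu_i|\bigr|\leq2\htop(f)$.
\end{corollary}
\begin{proof}
Extend $\sigma$ to $\bC$ and let it act on $H^*(X,\bQ)\otimes\bC$. The classes $\sigma y_i$ are generalized eigenvectors with eigenvalues $\sigma\mu_i$, and their product is nonzero. So every partial product of the $\sigma\mu_i$ is an eigenvalue of $F$. Apply \eqref{eq:yomdin} to the product of those outside the unit circle and to the product of those inside it.
\end{proof}

\subsection{Conjugates of dynamical degrees}
The usual elliptic proof of the Hodge index theorem, as in \cite{Gr90}, gives an inequality for certain forms that are not closed. In this subsection, products of forms are wedge products.

\begin{lemma}\label{lem:nonclosed}
Let $\gamma$ and $\Omega$ be as in Proposition \textup{\ref{prop:hodge}}. If $y$ is a smooth real $(1,1)$-form such that $y\,\Omega$ is closed, then
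\[
\int y^2\,\Omega\cdot\int\gamma^2\,\Omega\leq\Bigl(\int y\,\gamma\,\Omega\Bigr)^2.
\]
\end{lemma}
\begin{proof}
Take a closed real $(1,1)$-form $\eta$ such that $\eta\,\Omega$ is cohomologous to $y\,\Omega$. The operator $u\mapsto dd^cu\,\gamma\,\Omega$ is elliptic and self-adjoint, and its kernel consists of the constants. As $\int(y-\eta)\gamma\,\Omega=0$, we can change $\eta$ in its class so that $(y-\eta)\gamma\,\Omega=0$ at every point. Then $(y-\eta)^2\,\Omega\leq0$ pointwise. Since $\int y\,\eta\,\Omega=\int\eta^2\,\Omega$, this yields $\int y^2\,\Omega\leq\int\eta^2\,\Omega$. It remains to apply Proposition \ref{prop:hodge} to the class of $\eta$.
\end{proof}

\begin{proposition}\label{prop:perron}
If $0<p<n$ and $\mu_p>\mu_{p+1}$, then the only conjugate of $\lambda_p$ with absolute value $\lambda_p$ is $\lambda_p$ itself.
\end{proposition}
\begin{proof}
Fix a K\"ahler form $\omega$ and a number $\mu$ with $\mu_{p+1}<\mu<\mu_p$. Put
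\[
A=(f^N)^*\omega,\qquad B=\mu^N\omega,\qquad\gamma=A+B.
\]
Let $\bE$ be the mean with respect to the probability measure proportional to $\gamma^n$. We write $o(1)$ for forms whose pointwise $\gamma$-norms are uniformly bounded and tend to $0$ in this measure as $N\to\infty$.

At each point, choose a coframe $dz_i$ such that, with $e_i=\sqrt{-1}\,dz_i\,d\bar z_i$,
\[
A=\sum a_ie_i,\qquad B=\sum(1-a_i)e_i,\qquad 1\geq a_1\geq\dots\geq a_n\geq0.
\]
The sequence $\lambda_j\mu^{n-j}$ has a strict maximum at $j=p$. Therefore the mean of
\[
\binom np\frac{A^pB^{n-p}}{\gamma^n}=\sum_{|I|=p}\ \prod_{i\in I}a_i\prod_{i\notin I}(1-a_i)
\]
tends to $1$. This function of $(a_i)$ is at most $1$, with equality only when $a_p=1$ and $a_{p+1}=0$. Hence $A=e_++o(1)$ and $B=e_-+o(1)$, where $e_+=\sum_{i\leq p}e_i$ and $e_-=\sum_{i>p}e_i$.

Let $x$ and $x'$ be smooth real forms of degrees $2p$ and $2n-2p$. The form $(f^N)^*x$ is bounded for the metric $A$, and $\mu^{N(n-p)}x'$ is bounded for the metric $B$. It follows that
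\[
(f^N)^*x=\phi\,e_+^p+o(1),\qquad\mu^{N(n-p)}x'=\psi\,e_-^{n-p}+o(1).
\]
Here $\phi$ and $\psi$ are uniformly bounded real measurable functions. They depend on $N$, and only on the components of $x$ and $x'$ of bidegrees $(p,p)$ and $(n-p,n-p)$. For $x=\omega^p$ we may take $\phi=1$, and for $x'=\omega^{n-p}$ we may take $\psi=1$. With $D_N=\int A^p\omega^{n-p}$ we get
\begin{equation}\label{eq:pairing}
\frac1{D_N}\int(f^N)^*x\ x'=\bE(\phi\psi)+o(1).
\end{equation}

\textit{Claim: If $x$ and $x'$ are closed of bidegrees $(p,p)$ and $(n-p,n-p)$, then $\bE(\phi\psi)-\bE(\phi)\bE(\psi)\to0$.}
Pass to a subsequence on which the three means converge. After subtracting multiples of $\omega^p$ and $\omega^{n-p}$, we may assume that $\bE(\phi)\to0$ and $\bE(\psi)\to0$. As $x$ can be replaced by $-x$, it suffices to show that $\lim\bE(\phi\psi)\leq0$. Fix a small $\delta>0$ and put
\[
\Omega=(A+\delta B)^{p-1}(\delta A+B)^{n-p-1}.
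\]
By Proposition \ref{prop:hodge} there is a unique real $(1,1)$-form $y$ with
\begin{align*}
y\,\Omega&=(f^N)^*x\ B^{n-p-1}+\mu^{N(n-p)}A^{p-1}x'\\
&=\phi\,e_+^pe_-^{n-p-1}+\psi\,e_+^{p-1}e_-^{n-p}+o(1).
\end{align*}
The first line shows that $y\,\Omega$ is closed. Each factor of $\Omega$ lies between $\delta\gamma$ and $\gamma$. So, by compactness, the inverse of multiplication by $\Omega$ is bounded independently of $N$.

We have $\Omega=\Omega_0+o(1)$ with $\Omega_0=(e_++\delta e_-)^{p-1}(\delta e_++e_-)^{n-p-1}$. Multiplication by $\Omega_0$ maps the span of $e_+,e_-$ isomorphically onto the span of $e_+^pe_-^{n-p-1},\,e_+^{p-1}e_-^{n-p}$. Put $v=e_+^pe_-^{n-p}=\gamma^n/\binom np$, and let $\Gamma$ be the Gram matrix of $e_+,e_-$ for the pairing $(w,w')\mapsto w\,w'\,\Omega_0/v$. It is a constant matrix, equal to $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)+O(\delta)$. We obtain $y=se_++te_-+o(1)$ with $(s,t)\,\Gamma=(\psi,\phi)$. Consequently
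\[
y^2\,\Omega/v=2\phi\psi+O(\delta)+o(1),\qquad y\,\gamma\,\Omega/v=\phi+\psi+o(1),\qquad\gamma^2\,\Omega/v\geq\delta^{n-2}.
\]
Lemma \ref{lem:nonclosed} now gives $\lim\bE(\phi\psi)\leq O(\delta)$. Letting $\delta\to0$ proves the claim.
\smallskip

Apply \eqref{eq:pairing} and the claim to harmonic representatives. By Poincar\'e duality, the operators $F^N/D_N$ on $H^{2p}(X,\bR)$ are bounded, and all their limit points have rank one. In particular, the spectral radius of $F$ on this space is $\lambda_p$. Let $\kappa$ be the largest size of a Jordan block whose eigenvalue has absolute value $\lambda_p$. Then $D_N$ is comparable to $N^{\kappa-1}\lambda_p^N$, and the rank of a limit point is the number of such blocks of size $\kappa$. So there is exactly one. Its eigenvalue is real by uniqueness and positive because $D_N>0$; thus it is $\lambda_p$. Since $F$ is defined over $\bQ$, every conjugate of $\lambda_p$ also has a Jordan block of size $\kappa$. The proposition follows.
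\end{proof}

\section{Galois groups of units of small height}\label{sec:galois}
Suppose that Theorem \ref{th:arith} fails for some $\eps$, which we may take in $(0,1)$. Then there is a sequence of tuples $(\nu_i)$ as in the theorem with $\Lambda d^\eps\to0$. By \eqref{eq:height} we have $\hgt(\nu_i)\leq\Lambda/2$. As some $\nu_i$ is not a root of unity, the theorems of Northcott and Kronecker show that $d\to\infty$.

We keep this sequence in \S\ref{sec:galois} and \S\ref{sec:alt}. The word ``bounded'' and the symbols $O(1)$ and $o(1)$ refer to it. We pass to subsequences freely and always assume that $d$ is large.

\begin{notation}
\leavevmode
\begin{itemize}
\item $\cA$ is the set of all conjugates of the $\nu_i$, and $G$ is the Galois group of the field which they generate. It embeds in a product of $d$ copies of $S_d$, so $\log_2|G|\leq d^3$.
\item $M$ is the multiplicative group generated by $\cA$, tensored with $\bQ$ and written additively. The class of $z$ in $M$ is $[z]$.
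\item $\ell:M\to\bR$ is the linear map with $\ell[z]=\log|z|$.
\item For a subgroup $H\subset G$, the dimension of the span of the orbit $H[z]$ is $\rk(Hz)$.
\end{itemize}
\end{notation}

Every $x\in\cA$ satisfies
\begin{equation}\label{eq:small}
\hgt(x)\leq d^{-\eps}.
\end{equation}
We use Theorem \ref{th:AD} in the following form, with $s$ fixed and $D\leq d^{O(1)}$: if $s$ independent conjugates of $z$ are fixed by a subgroup of $G$ of index at most $D$, then
\begin{equation}\label{eq:AD}
\hgt(z)\geq D^{-1/s}d^{-o(1)}.
\end{equation}
The two conditions of the theorem enter only through the next lemma.

\begin{lemma}\label{lem:conditions}
The group $G$ acts faithfully on $M$. If $g\in G$ fixes $[\nu_1],\dots,[\nu_r]$, then $\ell\circ g=\ell$.
\end{lemma}
\begin{proof}
If $g$ acts trivially on $M$, then so does every conjugate of $g$. By \eqref{eq:Tor} these conjugates fix all $\nu_i$, and hence $g$ fixes $\cA$ pointwise.

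Let $c\in G$ be complex conjugation. Its fixed space $M^c$ is spanned by the classes of $|x|^2$, $x\in\cA$. By \eqref{eq:Abs} it is therefore spanned by the $[\nu_i]$. Write $\ell=\langle w,\cdot\rangle$ for a $G$-invariant inner product on $M\otimes\bR$. Since $\ell\circ c=\ell$, the vector $w$ lies in $M^c\otimes\bR$. So it is fixed by $g$.
\end{proof}

\subsection{Normal subgroups with orbits of bounded rank}
We first control the roots of unity which occur as ratios of conjugates.

\begin{lemma}\label{lem:torsion}
If $H\subset G$ has bounded exponent, then $|Hx|\leq|H[x]|\,d^{o(1)}$, uniformly in $x\in\cA$.
\end{lemma}
\begin{proof}
Let $e$ be the exponent. Replacing $H$ by a stabilizer, we may assume that it fixes $[x]$. Then $\zeta_g=gx/x$ is a root of unity for $g\in H$. For a prime $q$, let $\zeta_{g,q}$ be its $q$-primary part.

The rule $\xi\mapsto\zeta_{g,q}\cdot g\xi$ defines an affine action of $H$ on the cyclic group of $q$-power roots of unity in $\bQ(\cA)$. The image of $H$ contains at most $e$ translations. Its linear part is a subgroup of some $(\bZ/q^a)^\times$ of exponent at most $e$, so it has order at most $2e$. Hence $\zeta_{g,q}$ takes at most $2e^2$ values. If $k$ is the number of primes for which it is not identically $1$, then $|Hx|\leq(2e^2)^k$.

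For each of these $k$ primes, the condition $\zeta_{g,q}=1$ defines a proper subgroup of $H$. By averaging, the order of some $\zeta_g$ has at least $k/2$ prime factors. But $\zeta_g$ has degree at most $d^2$. Thus $\lceil k/2\rceil!\leq d^2$, and $k=o(\log d)$.
\end{proof}

Put $u=\lceil2/\eps\rceil$.

\begin{lemma}\label{lem:bounded}
Let $H$ be a normal subgroup of $G$ such that $\max_{x\in\cA}\rk(Hx)$ is bounded. Then $H\neq G$, and every $x\in\cA$ satisfies $|Hx|\leq d^{o(1)}$ and $\rk(Hx)<u$.
\end{lemma}
\begin{proof}
By Minkowski's theorem, $H$ acts on the span of each $H[x]$ through a group of bounded order. As $G$ is faithful on $M$, the exponent of $H$ is bounded. So $|Hx|\leq d^{o(1)}$ by Lemma \ref{lem:torsion}.

If $H=G$, then \eqref{eq:AD} with $s=1$ contradicts \eqref{eq:small} for any $\nu_i\neq1$. Suppose that $Hx$ contains $u$ independent elements. The stabilizer $G_x$ preserves $Hx$, so these elements are fixed by a subgroup of index at most $d\,|Hx|^u$. Then \eqref{eq:AD} gives $\hgt(x)\geq d^{-\eps/2-o(1)}$, which again contradicts \eqref{eq:small}.
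\end{proof}

Let $N_0$ be maximal among the normal subgroups of $G$ with $\rk(N_0x)<u$ for all $x\in\cA$. Then $N_0\neq G$, and
\begin{equation}\label{eq:N0}
|N_0[x]|\leq(2u)!,\qquad|N_0x|\leq d^{o(1)}\qquad(x\in\cA).
\end{equation}

\begin{lemma}\label{lem:cost}
Let $z$ be an element of $\cA$ or a quotient of two elements of $\cA$. Let $B\supset N_0$ be a subgroup of $G$ with $\rk(Bz)\geq s$, where $s$ is fixed. If a subgroup $H\subset G$ of index at most $D\leq d^{O(1)}$ preserves every $N_0$-orbit in $Bz$, then $\hgt(z)\geq D^{-1/s}d^{-o(1)}$. This applies in particular when $H$ fixes $z$ and centralizes $B/N_0$.
\end{lemma}
\begin{proof}
By \eqref{eq:N0}, any $s$ elements of $Bz$ are fixed by a subgroup of index $d^{o(1)}$ in $H$. Apply \eqref{eq:AD}.
\end{proof}

\subsection{A minimal normal subgroup}
Let $N/N_0$ be a minimal normal subgroup of $G/N_0$. It is a product of copies of a simple group $T$. By Lemma \ref{lem:bounded} and the maximality of $N_0$, we can choose $x\in\cA$ with $\rk(Nx)\to\infty$. Let $\overline N$ be the permutation group induced by $N$ on the set of $N_0$-orbits in $Nx$. It is transitive of degree at most $d$.

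\begin{lemma}\label{lem:large}
We have $\log|\overline N|/\log d\to\infty$.
\end{lemma}
\begin{proof}
Suppose that $|\overline N|\leq d^C$ on a subsequence. Let $W$ be the real span of $N[x]$ and $\rho$ its dimension. Give $W$ the $N$-invariant inner product which is dual to the quadratic form $\xi\mapsto\bE_{g\in N}\,\xi(g[x])^2$ on $W^*$. Then $\bE_{g\in N}\langle w,g[x]\rangle^2=|w|^2$ for all $w\in W$, and so $|[x]|^2=\rho$. Hence the squared cosine of the angle between $[x]$ and $g[x]$ has mean $1/\rho$.

Fix $j$. Choose $b_1,\dots,b_j\in N$ independently and uniformly, and consider the $2^j$ words $b_1^{e_1}\cdots b_j^{e_j}$ with $e_i\in\{0,1\}$. For two distinct words $w,w'$, some $b_i$ occurs exactly once in $w^{-1}w'$, so this element is uniform in $N$. Thus the squared cosines between the vectors $w[x]$, summed over ordered pairs of distinct words, have mean at most $4^j/\rho<1$. For some choice of the $b_i$ the Gram matrix of these vectors is therefore invertible. Then $B=\langle N_0,b_1,\dots,b_j\rangle$ satisfies $\rk(Bx)\geq2^j$.

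The group $G_x$ acts on $\overline N$ by conjugation. Let $H\subset G_x$ be the subgroup which fixes the images of the $b_i$. It has index at most $d^{1+Cj}$ in $G$, and it preserves every $N_0$-orbit in $Bx$. Lemma \ref{lem:cost} gives $\hgt(x)\geq d^{-(1+Cj)/2^j-o(1)}$. For large $j$ this contradicts \eqref{eq:small}.
\end{proof}

A transitive abelian group is regular, so $T$ is nonabelian. Since $N[x]\neq N_0[x]$, there is a simple factor $S/N_0\cong T$ of $N/N_0$ such that
\begin{equation}\label{eq:moves}
S[x]\neq N_0[x].
\end{equation}
The group $G$ permutes the simple factors, and there are at most $\log_2|G|\leq d^3$ of them. Hence every subgroup $U$ of $S/N_0$ satisfies
\begin{equation}\label{eq:centralizer}
[G:C_G(U)]\leq d^3\,[\Aut(T):C_{\Aut(T)}(U)].
\end{equation}

\begin{proposition}\label{prop:alternating}
The group $T$ is an alternating group $A_K$, with $K\leq d$ and $K\to\infty$.
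\end{proposition}
\begin{proof}
Write $\overline N=T^k$, and let $T_1,\dots,T_l$ be a minimal set of factors whose product is transitive. If $H$ is a point stabilizer, then the chain $H\subset HT_1\subset\dots\subset HT_1\cdots T_l$ is strict, and each step has index at least $m(T)$. So $m(T)^l\leq d$. The product of the other factors centralizes a transitive group, so it acts semiregularly and $|T|^{k-l}\leq d$. It follows that $m(T)\leq d$ and $m(T)^k\leq d^2$. Lemma \ref{lem:large} now gives $\log|T|/\log m(T)\to\infty$. By Proposition \ref{prop:CFSG} (i), it remains to exclude classical groups of unbounded dimension.

Suppose that $T$ is such a group. Fix a large $j$, take $U\subset S/N_0$ as in Proposition \ref{prop:CFSG} (ii), and let $B\subset S$ be its preimage. The conjugates of $U$ generate $T$, so by \eqref{eq:moves} we may assume that $B[x]\neq N_0[x]$. Let $B_0$ be the kernel of the action of $B$ on the span of $B[x]$. Then $B_0N_0/N_0$ is a proper normal subgroup of the quasisimple group $U$, and hence is central. Thus
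\[
|B/B_0|\geq|\mathrm{PSL}_j(q)|\geq2^{j(j-1)/2}.
\]
For large $j$, Minkowski's theorem gives $\rk(Bx)\geq j^{3/2}$. By \eqref{eq:centralizer}, the group $G_x\cap C_G(U)$ has index at most $d^{4+Cj}$. Lemma \ref{lem:cost} then yields $\hgt(x)\geq d^{-(4+Cj)/j^{3/2}-o(1)}$. For large $j$ this contradicts \eqref{eq:small}.
\end{proof}

\section{The alternating case}\label{sec:alt}
We identify $S/N_0$ with $A_K$, and write $\bar g$ for the image of $g\in S$. Fix a prime $p>(2u)!$ with $6/(p-1)\leq\eps/4$. We call $t\in S$ a \textit{lifted cycle} if $t$ has $p$-power order and $\bar t$ is a $p$-cycle. Its \textit{support} is that of $\bar t$. Every $p$-cycle is the image of a lifted cycle.

\subsection{Heights and supports}

\begin{lemma}\label{lem:eta}
Let $z$ be an element of $\cA$ or a quotient of two elements of $\cA$. If a lifted cycle $t$ moves $[z]$, then
\[
\hgt(z)\geq\eta:=K^{-1}d^{-\eps/3}.
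\]
\end{lemma}
\begin{proof}
Put $B=\langle N_0,t\rangle$. A rational matrix of order $p$ has size at least $p-1$, so $\rk(Bz)\geq p-1$. The centralizer of a $p$-cycle in $\Aut(A_K)=S_K$ has index at most $K^p$. By \eqref{eq:centralizer}, the index of $G_z\cap C_G(B/N_0)$ is at most $d^2\cdot d^3K^p\leq d^6K^{p-1}$. Apply Lemma \ref{lem:cost} with $s=p-1$.
\end{proof}

The $p$-cycles generate $A_K$, so by \eqref{eq:moves} some lifted cycle moves $[x]$. Comparing Lemma \ref{lem:eta} with \eqref{eq:small}, we get $K\geq d^{2\eps/3}$. Therefore $d<\binom Ku$.

For $y\in\cA$, the stabilizer in $A_K$ of the orbit $N_0[y]$ has index at most $d$. Proposition \ref{prop:DM} attaches to it a set $J(y)$ with $|J(y)|<u$. These sets have the following properties.
\begin{enumerate}
\item[(J1)] $J(y)$ depends only on $[y]$, and $J(gy)=\bar gJ(y)$ for $g\in S$.
\item[(J2)] The set $gN_0[y]$ depends only on $y$ and on the restriction of $\bar g$ to $J(y)$.
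\item[(J3)] A lifted cycle whose support is disjoint from $J(y)$ fixes $[y]$.
\end{enumerate}
The first two are immediate. For the third, the lifted cycle has $p$-power order and permutes the set $N_0[y]$, which has fewer than $p$ elements by \eqref{eq:N0}.

For $\gamma\in G$ put
\[
\ell_\gamma=\ell\circ\gamma^{-1},\qquad J_\gamma=\bigcup_{i=1}^rJ(\gamma\nu_i).
\]
By (J3) and Lemma \ref{lem:conditions},
\begin{equation}\label{eq:invariance}
\ell_\gamma\circ t=\ell_\gamma\quad\text{for every lifted cycle $t$ whose support is disjoint from $J_\gamma$.}
\end{equation}

Choose $\gamma_0$ for which $m:=|J_{\gamma_0}|$ is maximal. We have $m\geq1$, since $J(x)\neq\emptyset$ by \eqref{eq:moves}. Put $y_i=\gamma_0\nu_i$, and let $R$ be the set of $i$ with $J(y_i)\neq\emptyset$. Then $|R|\geq m/u$.

For $i\in R$, choose a lifted cycle $t_i$ whose support $I_i$ meets $J(y_i)$ in exactly one point, and put $z_i=y_i/(t_iy_i)$. The set $J(t_iy_i)$ contains a point outside $J(y_i)$. Take a lifted cycle whose support contains this point and no other point of $J(y_i)\cup J(t_iy_i)$. It fixes $[y_i]$ by (J3) and moves $[t_iy_i]$ by (J1). So it moves $[z_i]$, and Lemma \ref{lem:eta} gives
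\begin{equation}\label{eq:lower}
\sum_{i\in R}\hgt(z_i)\geq\frac mu\,\eta.
\end{equation}

\subsection{A biased average}
We now bound the same sum from above, with a saving of $m/K$.

\begin{proposition}\label{prop:upper}
We have $\displaystyle\sum_{i\in R}\hgt(z_i)\leq2^{u+2}p\,\frac mK\,\Lambda$.
\end{proposition}
\begin{proof}
We have $\hgt(z_i)\leq2\hgt(\nu_i)$, and $2\sum_i\hgt(\nu_i)\leq\Lambda$ by \eqref{eq:height}. This settles the case $m>K/2$, so assume that $m\leq K/2$.

Fix $\gamma\in G$. For $i\in R$, let $\cE_i$ be the set of $g\in S$ with $\bar gI_i\cap J_\gamma\neq\emptyset$. The element $gt_ig^{-1}$ is a lifted cycle with support $\bar gI_i$. By \eqref{eq:invariance}, the number
\[
\ell_\gamma(g[z_i])=\ell_\gamma(g[y_i])-\ell_\gamma(gt_i[y_i])
\]
vanishes unless $g\in\cE_i$. Since $\cE_it_i=\cE_i$, it follows that
\begin{equation}\label{eq:event}
\bE_{g\in S}\,|\ell_\gamma(g[z_i])|\leq2\,\bE_{g\in S}\bigl(\mathbf 1_{\cE_i}(g)\,|\ell_\gamma(g[y_i])|\bigr).
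\end{equation}

We define a second probability measure on $S$, which depends on $\gamma$ but not on $i$. Choose $Y\subset\{1,\dots,K\}$ with $J_\gamma\subset Y$ and $|Y|=m$. Mark each point of $J_{\gamma_0}$ independently with probability $1/2$. Map the marked points into $Y$, and the unmarked points of $J_{\gamma_0}$ into the complement of $Y$, by independent uniform injections. Extend the resulting map to an even permutation in any way, and choose $g$ uniformly among its preimages in $S$. Let $\bE^\gamma$ denote the mean for this biased measure.

Fix $i\in R$ and put $j=|J(y_i)|<u$. Let $a:J(y_i)\to\{1,\dots,K\}$ be an injection, and let $v$ be the number of its values in $Y$. The biased probability that $\bar g$ restricts to $a$ is at least
\[
2^{-j}m^{-v}K^{v-j}\geq2^{-u}K^{-j}(K/m)^v.
\]
We compare this with the uniform probability that $\bar g$ restricts to $a$ and $g\in\cE_i$.
\begin{itemize}
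\item If the image of $a$ meets $J_\gamma$, then $v\geq1$, and the uniform probability is at most $2K^{-j}$.
\item Otherwise, a point of $I_i\setminus J(y_i)$ has to be mapped into $J_\gamma$. So the uniform probability is at most $2K^{-j}\cdot pm/(K-j)\leq4p\,(m/K)K^{-j}$.
\end{itemize}
In both cases the uniform probability is at most $2^{u+2}p\,m/K$ times the biased one.

Both measures are uniform on each coset $gN_0$, and $\cE_i$ is a union of cosets. By (J2), the average of $|\ell_\gamma(g[y_i])|$ over a coset depends only on the restriction $a$. Summing over $a$ and using \eqref{eq:event}, we obtain
\[
\bE_{g\in S}\,|\ell_\gamma(g[z_i])|\leq2\cdot2^{u+2}p\,\frac mK\ \bE^\gamma|\ell_\gamma(g[y_i])|.
\]
For every $g$ we have $\sum_i|\ell_\gamma(g[y_i])|=\sum_i\bigl|\log|\gamma^{-1}g\gamma_0\nu_i|\bigr|\leq\Lambda$. Now sum over $i\in R$ and average over $\gamma\in G$. By \eqref{eq:height}, the left-hand side becomes $2\sum_{i\in R}\hgt(z_i)$, and the proposition follows.
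\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{th:arith}}]
For the supposed sequence of counterexamples, \eqref{eq:lower} and Proposition \ref{prop:upper} give
\[
\Lambda\geq\frac{K\eta}{2^{u+2}pu}=\frac{d^{-\eps/3}}{2^{u+2}pu}.
\]
The numbers $u$ and $p$ depend only on $\eps$. This contradicts $\Lambda d^\eps\to0$.
\end{proof}

\section{Entropy}\label{sec:entropy}

\begin{proof}[Proof of Theorem \textup{\ref{th:main}}]
Since $\htop(f)>0$, we have $n\geq2$, and not all multipliers are $1$. Let $d=b_2(X)$, or $d=\rho(X)$ in the projective case. By Proposition \ref{prop:frame} (i), the multipliers are eigenvalues of an automorphism of a free abelian group of rank $d$. So they are units of degree at most $d$, and they take at most $d$ distinct values.

Let $p_1<\dots<p_{r-1}$ be the indices $p$ with $\mu_p>\mu_{p+1}$, and put $p_0=0$ and $p_r=n$. Define
\[
\nu_j=\lambda_{p_j}/\lambda_{p_{j-1}}=\mu_{p_j}^{\,p_j-p_{j-1}}\qquad(j=1,\dots,r).
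\]
Then $r\leq d$, and the $\nu_j$ are positive units of degree at most $d$, not all equal to $1$.

The conjugates of the multipliers are eigenvalues of $F$ on $H^2(X,\bC)$. Hence Proposition \ref{prop:frame} (ii) gives \eqref{eq:Abs}. If every $\sigma\nu_j/\nu_j$ is a root of unity, then $|\sigma\lambda_{p_j}|=\lambda_{p_j}$ for all $j$. By Proposition \ref{prop:perron}, $\sigma$ then fixes every $\lambda_{p_j}$, and so every $\nu_j$. This is \eqref{eq:Tor}. Theorem \ref{th:arith} and Corollary \ref{cor:sum} now yield
\[
c'(\eps)\,d^{-\eps}\leq\max_\sigma\sum_{j=1}^r\bigl|\log|\sigma\nu_j|\bigr|=\max_\sigma\sum_{i=1}^n\bigl|\log|\sigma\mu_i|\bigr|\leq2\htop(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor:first}}]
Log-concavity gives $\lambda_p\leq\lambda_1^p$. Therefore $\lambda_1-1\geq\log\lambda_1\geq\htop(f)/n$, and Theorem \ref{th:main} applies.
\end{proof}

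\begin{thebibliography}{BMS26}

\bibitem[AD99]{AD99}
F.~Amoroso and S.~David,
\textit{Le probl\`eme de Lehmer en dimension sup\'erieure.}
J. Reine Angew. Math. \textbf{513} (1999), 145--179.

\bibitem[AM16]{AM16}
F.~Amoroso and D.~Masser,
\textit{Lower bounds for the height in Galois extensions.}
Bull. Lond. Math. Soc. \textbf{48} (2016), 1008--1012.

\bibitem[Ba22]{Ba22}
E.~Bayer-Fluckiger,
\textit{Automorphisms of K3 surfaces, signatures, and isometries of lattices.}
arXiv:2209.06698; J. Eur. Math. Soc., DOI 10.4171/JEMS/1598.

\bibitem[BMS26]{BMS26}
E.~Bayer-Fluckiger, S.~Muller and M.~Sch\"utt,
\textit{Dynamical degrees of automorphisms of non-projective hyperk\"ahler manifolds.}
arXiv:2610.14243.

\bibitem[BT20]{BT20}
E.~Bayer-Fluckiger and L.~Taelman,
\textit{Automorphisms of even unimodular lattices and equivariant Witt groups.}
J. Eur. Math. Soc. \textbf{22} (2020), 3467--3490.

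\bibitem[Ca18]{Ca18}
S.~Cantat,
\textit{Automorphisms and dynamics: a list of open problems.}
Proceedings of the International Congress of Mathematicians (Rio de Janeiro, 2018), Vol.~II.

\bibitem[Di19]{Di19}
V.~Dimitrov,
\textit{A proof of the Schinzel--Zassenhaus conjecture on polynomials.}
arXiv:1912.12545.

\bibitem[DN06]{DN06}
T.-C.~Dinh and V.-A.~Nguy\^en,
\textit{The mixed Hodge--Riemann bilinear relations for compact K\"ahler manifolds.}
Geom. Funct. Anal. \textbf{16} (2006), 838--849.

\bibitem[DM96]{DM96}
J.D.~Dixon and B.~Mortimer,
Permutation Groups.
Graduate Texts in Mathematics 163, Springer, New York, 1996.

\bibitem[Do79]{Do79}
E.~Dobrowolski,
\textit{On a question of Lehmer and the number of irreducible factors of a polynomial.}
Acta Arith. \textbf{34} (1979), 391--401.

\bibitem[Gr90]{Gr90}
M.~Gromov,
\textit{Convex sets and K\"ahler manifolds.}
Advances in Differential Geometry and Topology, World Scientific, 1990, 1--38.

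\bibitem[Gr03]{Gr03}
M.~Gromov,
\textit{On the entropy of holomorphic maps.}
Enseign. Math. \textbf{49} (2003), 217--235.

\bibitem[KL90]{KL90}
P.~Kleidman and M.~Liebeck,
The Subgroup Structure of the Finite Classical Groups.
London Math. Soc. Lecture Note Series 129, Cambridge University Press, 1990.

\bibitem[LX17]{LX17}
B.~Lehmann and J.~Xiao,
\textit{Correspondences between convex geometry and complex geometry.}
\'Epijournal G\'eom. Alg\'ebrique \textbf{1} (2017).

\bibitem[MM26]{MM26}
G.~Martin and G.~Mezzedimi,
\textit{Minimal dynamical degrees on projective hyper-K\"ahler manifolds.}
arXiv:2612.27159.

\bibitem[Mc02]{Mc02}
C.T.~McMullen,
\textit{Dynamics on K3 surfaces: Salem numbers and Siegel disks.}
J. Reine Angew. Math. \textbf{545} (2002), 201--233.

\bibitem[Mc07]{Mc07}
C.T.~McMullen,
\textit{Dynamics on blowups of the projective plane.}
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{105} (2007), 49--89.

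\bibitem[Mc16]{Mc16}
C.T.~McMullen,
\textit{Automorphisms of projective K3 surfaces with minimum entropy.}
Invent. Math. \textbf{203} (2016), 179--215.

\bibitem[Po16]{Po16}
D.~Popovici,
\textit{Sufficient bigness criterion for differences of two nef classes.}
Math. Ann. \textbf{364} (2016), 649--655.

\bibitem[Se07]{Se07}
J.-P.~Serre,
\textit{Bounds for the orders of the finite subgroups of $G(k)$.}
Group Representation Theory, EPFL Press, Lausanne, 2007, 405--450.

\bibitem[Ta22]{Ta22}
Y.~Takada,
\textit{Lattice isometries and K3 surface automorphisms: Salem numbers of degree $20$.}
arXiv:2210.12946.

\bibitem[Ta24]{Ta24}
Y.~Takada,
\textit{Characteristic polynomials of isometries of even unimodular lattices.}
arXiv:2401.12620.

\bibitem[Xi25]{Xi25}
J.~Xie,
\textit{Numerical action for endomorphisms.}
arXiv:2502.04779.

\bibitem[Yo87]{Yo87}
Y.~Yomdin,
\textit{Volume growth and entropy.}
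Israel J. Math. \textbf{57} (1987), 285--300.

\end{thebibliography}
\end{document}
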